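\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\newtheorem{conjecture}[question]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Isomorphism Rigidity and Completely Positive Entropy]{Isomorphism Rigidity for Algebraic Actions with Completely Positive Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an algebraic action with completely positive entropy can remember its dual module. Let $X,Y$ be finitely presented algebraic actions of a virtually free group on totally disconnected groups, and suppose that no nonzero point of $Y$ is supported on finitely many cosets of a cyclic subgroup. We prove that every measurable equivariant map $X\to Y$ is almost everywhere equal to a continuous one. For actions with this support property, measure conjugacy and topological conjugacy coincide. Every finitely presented totally disconnected algebraic action of a free group has a canonical quotient with the property, and its topological conjugacy class is a measure conjugacy invariant. We obtain mixing actions with finite and completely positive sofic entropy between which all measurable equivariant maps are affine, which is impossible for free actions of amenable groups. The parity-check shifts of Austin-Bowen-Shriver turn out to have centralizer of order at most two. Lastly, we prove affine rigidity for a family which includes actions on connected groups.
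\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks how much of a $\ZZ(\Gamma)$-module can be read off from its dual action once the group law is forgotten. Let $\Gamma$ be a countable group and $A$ a countable $\ZZ(\Gamma)$-module. Then $\Gamma$ acts by automorphisms on the compact group $X=\widehat A$ and preserves the Haar measure $m_X$. Such actions are called algebraic, and we call the action finitely presented if $A$ is. A class of algebraic actions has \emph{isomorphism rigidity} if every measure conjugacy between its members is almost everywhere equal to a continuous affine map. Within such a class the measure-preserving action determines the module.

For $\Gamma=\ZZ^d$ the answer is governed by entropy. Rudolph-Schmidt \cite{RS} proved that an algebraic action with completely positive entropy is a Bernoulli shift, so that it remembers nothing about $A$ except one number. At the other extreme, isomorphism rigidity was proved for many mixing actions of entropy zero by Kitchens-Schmidt \cite{KS}, Katok-Katok-Schmidt \cite{KKS}, Einsiedler-Ward \cite{EW} and Einsiedler-Lindenstrauss \cite{EL}, although Bhattacharya \cite{Bh} found continuous conjugacies which are not affine. The restriction to entropy zero is forced over every infinite amenable group. By Austin's theorem \cite{Au}, a free ergodic action of positive entropy has a Bernoulli direct factor, and so it has a very large group of measurable automorphisms.

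Beyond amenable groups, Hayes opens \cite{Ha} with the problem of deciding which invariants of $A$ depend only on the dynamics of $\widehat A$. He proves that the Fuglede-Kadison determinant is one of them: if $\Gamma$ is sofic and $f\in M_n(\ZZ(\Gamma))$ is injective on $\ell^2(\Gamma)^{\oplus n}$, then the dual $X_f$ of $\ZZ(\Gamma)^{\oplus n}/\ZZ(\Gamma)^{\oplus n}f$ has entropy $\log\det f$. Later work of Lind-Schmidt \cite{LS} and Li-Liu \cite{LL} shows that certain of these actions are Bernoulli, as in the abelian case. In the other direction, Austin-Bowen-Shriver \cite{ABS} found algebraic actions of virtually free groups which have completely positive entropy and no Bernoulli direct factor. To our knowledge, isomorphism rigidity has not been established for any action with completely positive entropy.

We show that over virtually free groups, rigidity follows from a geometric condition which is compatible with completely positive entropy. If $A$ is finitely presented and $\widehat A$ is totally disconnected, then $\widehat A$ is a subgroup of $K^\Gamma$ for a finite abelian group $K$, and is a subshift of finite type. We call these actions \emph{algebraic shifts of finite type}.

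\begin{definition}
A subset of $\Gamma$ is \emph{thin} if it is contained in $\ip{\gamma}E$ for some $\gamma\in\Gamma$ and some finite $E\subseteq\Gamma$. A subshift is \emph{branching} if no two distinct points of it agree outside a thin set.
\end{definition}

Thus an algebraic shift is branching when no nonzero point has thin support. The following is our main theorem.

\begin{theorem}\label{T:main}
Let $\Gamma$ be an infinite, finitely generated, virtually free group. Let $X,Y$ be algebraic shifts of finite type over $\Gamma$, with $Y$ branching.

(i): Every measurable equivariant map $(X,m_X)\to Y$ is almost everywhere equal to a continuous one, and up to null sets there are only finitely many such maps.

(ii): If $\Omega$ is a Bernoulli shift, then every measurable equivariant map $X\times\Omega\to Y$ depends, almost everywhere, only on the first coordinate.

(iii): If $X$ is also branching, then the measure conjugacies $(X,m_X)\to(Y,m_Y)$ are exactly the topological conjugacies $X\to Y$, up to null sets.
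\end{theorem}

No ergodicity is assumed, and the maps in (i) and (ii) need not send Haar measure to Haar measure. These two parts also hold when $X$ is any finite-state Markov chain over a free group and $Y$ is any branching subshift of finite type (Theorem \ref{T:general}). Part (iii) shows that, for branching actions, the numbers of points fixed by the finite index subgroups are invariants of measure conjugacy. Without the branching hypothesis we still obtain an invariant.

\begin{theorem}\label{T:quotient}
Let $\Gamma$ be a nontrivial finitely generated free group. Every algebraic shift of finite type $X$ has a largest algebraic quotient $X^\sharp$ which is a branching shift of finite type. If $X\times\Omega$ and $Y\times\Omega'$ are measure conjugate, where $\Omega,\Omega'$ are possibly trivial Bernoulli shifts, then $X^\sharp$ and $Y^\sharp$ are topologically conjugate.
\end{theorem}

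For parity-check shifts we can identify all the continuous maps. This gives isomorphism rigidity with completely positive entropy.

\begin{theorem}\label{T:cpe}
Let $\Gamma=\FF_r$ be the free group of rank $r\geq4$. There is a sofic approximation $\Sigma$ of $\Gamma$, and for each nonzero finite $\ZZ(\Gamma)$-module $V$ an algebraic shift of finite type $Z_V\subseteq V^{\Gamma\times\{1,2\}}$, with the following properties.

(i): The action on $Z_V$ is mixing and essentially free. Its Haar measure has entropy $\log|V|$ with respect to $\Sigma$, and every nontrivial factor has positive entropy with respect to $\Sigma$.

(ii): The measurable equivariant maps $Z_V\to Z_W$ are, up to null sets, the maps $x\mapsto\theta\circ x+w$, where $\theta\in\Hom_{\ZZ(\Gamma)}(V,W)$ and $w\in Z_W$ is a fixed point.

(iii): $Z_V$ and $Z_W$ are measure conjugate if and only if $V\cong W$ as modules.
\end{theorem}

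For instance, if $\Gamma$ is free on $a,b,c,d$ and $V=\ZZ/p\ZZ$, then $Z_V$ is the dual of $\ZZ(\Gamma)^{\oplus2}/\ZZ(\Gamma)^{\oplus3}f$ for
\[f=\begin{bmatrix}p&0\\0&p\\1+a+b&1+c+d\end{bmatrix}.\]
For $p$ prime, varying the module structure on $(\ZZ/p\ZZ)^n$ gives at least $|GL_n(\ZZ/p\ZZ)|^{r-1}$ measure conjugacy classes of entropy $n\log p$. The same argument shows that the examples of \cite{ABS} have centralizer of order at most two, and trivial centralizer when the checks have odd length (Corollary \ref{C:ABS}). By coinduction, the rigidity statements pass to every countable torsion-free acylindrically hyperbolic group (Corollary \ref{C:coind}). A variant of the proof applies to connected groups.

\begin{theorem}\label{T:connected}
Let $d\geq1000$ and $\Gamma=\ip{s_1,\dots,s_d\mid s_1^3,\dots,s_d^3}$. For a compact metrizable abelian group $V$, let
\[Z_V=\{x\in V^\Gamma:x(g)+x(gs_j)+x(gs_j^2)=0\text{ for all }g\in\Gamma,\ 1\leq j\leq d\}.\]
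The shift action on $Z_V$ is mixing. Every measurable equivariant map $Z_V\to Z_W$ is almost everywhere of the form $x\mapsto\theta\circ x+w$, with $\theta\colon V\to W$ a continuous homomorphism and $w$ constant. In particular, the measure conjugacy class of $Z_V$ determines $V$.
\end{theorem}

We comment on the limits of these results. Theorem \ref{T:main} fails as soon as $Y$ has a nonzero finitely supported point $t$, since then $\omega\mapsto\sum_g\omega(g)\,gt$ is a nonconstant equivariant map from $\{0,1\}^\Gamma$ to $Y$. We make no claim about entropy in Theorem \ref{T:connected}. We also do not prove rigidity for the actions $X_f$ with $f$ square and injective on $\ell^2$, which are the main subject of \cite{Ha}. See Section \ref{S:questions}.

Let us outline the proof of Theorem \ref{T:main}. Rigidity proofs over $\ZZ^d$ rely on commuting transformations, which are not available here. Instead we cut the Cayley tree along a random set of widely separated edges. For each resulting piece we keep the point $x\in X$ on that piece, resample it elsewhere, and record where the value of a given measurable map $\phi$ has changed inside the piece. Since $\phi$ is measurable, the recorded set has small density. An entropy inequality then says that its average degree is at most about $2$. On the other hand, two points of $Y$ differ on a tree which branches at bounded intervals, and the cuts are too far apart to supply the leaves which would compensate for this branching. So away from the cuts nothing changes at all, and $\phi$ is a local rule.

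The entropy inequality is proved by Bowen's splitting argument for the $f$-invariant \cite{Bf,BM}. For factors of Bernoulli shifts, its use in bounding the degree of sparse subgraphs is well known, see \cite{BS,Ra,CHV}. The idea that expansion of a parity-check code restricts measurable maps into it appears in \cite{ABS}, in the form of shattering of model spaces. The new step is the use of separated cuts, which turns an approximate statement of this kind into an exact one.

\section{Preliminaries}

\subsection{Notation and Terminology}

The shift action on $K^\Gamma$ is $(gx)(h)=x(g^{-1}h)$. Continuous equivariant maps between subshifts are given by local rules. They send points which agree off a thin set to points which agree off a thin set, so branching is invariant under topological conjugacy. Measurable maps need only be equivariant almost everywhere, and Bernoulli shifts may have any standard base. We write $H$ for Shannon entropy and $I$ for mutual information. We set $\TT=\RR/\ZZ$, and write $|t|$ for the distance from $t\in\TT$ to $0$.

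Until Section \ref{S:parity}, unless we say otherwise, $\Gamma$ is free on $s_1,\dots,s_r$ and $T$ is its Cayley tree. We write $o$ for the identity vertex and $e_i$ for the edge from $o$ to $s_i$. A \emph{cell} is a vertex or an edge. The group acts freely on cells and on oriented edges. The distance between two cells is the least distance between their vertices, and $B(v,n)$ is the ball of radius $n$ about $v$, viewed as a subtree. Deleting an edge leaves two \emph{half-trees}. Paths, rays and lines are always geodesic.

We use the mass transport principle in the following form. If $m(u,v)\geq0$ is a random function on $\Gamma\times\Gamma$ whose law is invariant under the diagonal action, then $\EE\sum_vm(o,v)=\EE\sum_um(u,o)$.

\subsection{Preliminaries on Tree Shifts and Markov Measures}

\begin{definition}
Suppose we are given a finite set $K_c$ for each cell $c$, and a map $K_v\to K_e$ whenever $v$ is an endpoint of $e$, and that these data are $\Gamma$-invariant. The associated \emph{tree shift} consists of all $y\in\prod_cK_c$ such that $y_v$ is mapped to $y_e$ whenever $v$ is an endpoint of $e$. It is \emph{algebraic} if the $K_c$ are abelian groups and the maps are homomorphisms.
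\end{definition}

Every subshift of finite type is conjugate to a tree shift: for large $n$, record the pattern on $B(v,n)$ at the vertex $v$, and the pattern on $B(u,n)\cap B(v,n)$ at the edge $uv$. Algebraic shifts of finite type become algebraic tree shifts in this way. Conversely, the dual of an algebraic tree shift is finitely presented. If two points of a tree shift have the same symbol at an edge, we may \emph{splice} them, using one point on one half-tree and the other point on the other.

\begin{definition}
An invariant probability measure $\mu$ on a tree shift is \emph{Markov} if, for $x$ with law $\mu$ and every edge $e$, the restrictions of $x$ to the two half-trees of $e$ are conditionally independent given $x_e$.
\end{definition}

After the above recoding with $n=1$, this includes the finite-state Markov chains of \cite{BM}. Haar measure on an algebraic tree shift is Markov, because splicing shows that $\{x:x_e=0\}$ is the direct product of its restrictions to the two half-trees.

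We record two consequences of the definition. Let $C$ be a subtree. Given $x|_C$, the restrictions of $x$ to the half-trees hanging off $C$ are independent, and the law of each depends only on the symbol at the edge attaching it to $C$. Also, if $C$ is finite, then adding one vertex at a time gives
\begin{equation}\label{E:tree}
H(x|_C)=\sum_{\text{vertices }v\in C}H(x_v)-\sum_{\text{edges }e\in C}H(x_e).
\end{equation}

\section{The Main Reduction}

In this section we reduce the branching hypothesis to a uniform statement about trees. For two points $y,y'$ of a tree shift, let $\Delta(y,y')$ be the set of cells at which they differ. This is a subgraph of $T$, since the symbol at an edge is determined by the symbol at either endpoint. Its \emph{core} $\Delta^\circ(y,y')$ is the union of all lines contained in it. Every vertex of the core has degree at least two in the core.

\begin{lemma}\label{L:pump}
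Let $Y$ be a branching tree shift. There is an integer $\ell\geq 2$ such that the following hold for all $y,y'\in Y$.

(i): Every vertex of $\Delta(y,y')$ is at distance less than $\ell$ from a vertex of $\Delta^\circ(y,y')$.

(ii): Every path with $\ell$ edges in $\Delta^\circ(y,y')$ has an interior vertex of degree at least three in $\Delta^\circ(y,y')$.

\noindent In particular, if $y\neq y'$, then $\Delta(y,y')$ contains a tree with infinitely many ends.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta(y,y')$. The configuration equal to $y'$ on one component of $\Delta$ and to $y$ elsewhere lies in $Y$. As finite sets are thin, every component of $\Delta$ is infinite. We may also assume that $\Delta$ is connected. Put $\ell=2r\max_e|K_e|^2+1$.

\emph{Claim: for every path with $\ell$ edges in $\Delta$, some ray in $\Delta$ starts at an interior vertex of the path with an edge not on the path.}

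Orient the path. By the choice of $\ell$ it contains distinct edges $e,e'$ such that $e'=\gamma e$ as oriented edges for some $\gamma\in\Gamma$, and $(y_e,y'_e)=(y_{e'},y'_{e'})$. Since $e$ and $\gamma e$ are coherently oriented, they lie on the axis of $\gamma$. Let $Q$ be the component of $T\setminus\{e,e'\}$ between them. The sets $\gamma^n(Q\cup\{e\})$, $n\in\ZZ$, partition the cells of $T$. Extend the restrictions of $y$ and $y'$ to $Q\cup\{e\}$ so that they become $\gamma$-invariant. As the symbols at $e$ and $e'$ match, we obtain points $z,z'\in Y$, and they differ at $e$. If the claim fails, then the tree $\Delta\cap Q$ contains no ray, so it is finite. Then $z$ and $z'$ agree outside a thin set. This contradiction proves the claim.

For (i), choose a ray in $\Delta$ from the given vertex and apply the claim to its first $\ell$ edges. The new ray and the remainder of the old one form a line. For (ii), extend the path to a line in the core. The ray given by the claim forms a line with half of it, so its first edge lies in the core.
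\end{proof}

\section{Continuity of Measurable Equivariant Maps}

\subsection{Main Technical Lemmas}

Fix a Markov measure $\mu$ on a tree shift. Let $x$ have law $\mu$, and let $\omega=(\omega_v)_{v\in\Gamma}$ be independent identically distributed labels, independent of $x$. Let $S$ be a set of edges which is a measurable equivariant function of $(x,\omega)$. Write $\chi_e$ for the indicator of the event $e\in S$, and $\chi_v=(\chi_e)_{e\ni v}$. The first lemma expresses the invariance of Bowen's $f$-invariant \cite{Bf,BM}, and we give his splitting argument in the form we need.

\begin{lemma}\label{L:entropy}
We have $H(\chi_o\mid x_o)\geq\sum_{i=1}^rH(\chi_{e_i}\mid x_{e_i})$.
\end{lemma}

\begin{proof}
Both sides are continuous under convergence in probability of the $\chi_{e_i}$. So we may assume that $\omega_v$ takes finitely many values, and that $\chi_e$ depends only on the values of $(x,\omega)$ within a bounded distance of $e$.

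By a \emph{labeling} we mean an equivariant family $W=(W_c)$ of finite-valued functions of $(x,\omega)$, indexed by cells, such that $W_e$ is a function of $W_v$ whenever $v$ is an endpoint of $e$. Set
\[\mathcal B(W)=H(W_o)-\sum_{i=1}^rH(W_{e_i}).\]
Let $e$ be an edge with endpoints $u,v$, and let $\xi$ be a function of $W_u$. Adjoin $\xi$ to $W_e$ and to $W_v$, and extend this change equivariantly. The result is a labeling. As the action on cells is free, $\mathcal B$ changes by
\begin{equation}\label{E:move}
H(\xi\mid W_v)-H(\xi\mid W_e)\leq0.
\end{equation}

Let $U_v=(x_v,\omega_v)$ and $U_e=x_e$, and let $W_c=(U_c,\chi_c)$. Fix a large $n$. For $j=1,\dots,n$ in turn, and for each orbit of ordered pairs of vertices $(w,v)$ at distance $j$, apply the above move to $W$ with $\xi=U_w$ and with $u$ the neighbor of $v$ in the direction of $w$. At the end we have adjoined $U|_{B(v,n)}$ at each vertex $v$, and $U|_{B(u,n)\cap B(v,n)}$ at each edge $uv$. For large $n$ these determine the original labels. By (\ref{E:move}),
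\[\mathcal B(W)\geq H(U|_{B(o,n)})-\sum_{i=1}^rH(U|_{B(o,n)\cap B(s_i,n)}).\]
The law of $U$ is Markov, so we may expand the right side using (\ref{E:tree}). For a cell $c$, the vertices $v$ with $c\in B(v,n)$ span a finite nonempty tree $T_c$. The number of translates of $c$ in $B(o,n)$ is the number of vertices of $T_c$. The total number of translates of $c$ in the sets $B(o,n)\cap B(s_i,n)$ is the number of edges of $T_c$. These differ by one, so the right side equals $\mathcal B(U)$. Therefore
\[0\leq\mathcal B(W)-\mathcal B(U)=H(\chi_o\mid x_o,\omega_o)-\sum_{i=1}^rH(\chi_{e_i}\mid x_{e_i}),\]
and dropping the conditioning on $\omega_o$ proves the lemma.
\end{proof}

Define the edge density and the vertex density of $S$ by
\[\delta=\sum_{i=1}^r\PP(e_i\in S)=\tfrac12\EE\deg_S(o),\qquad\nu=\PP(\deg_S(o)\geq1).\]

\begin{lemma}\label{L:sparse}
There is a constant $M$, depending only on $\mu$, such that $(\delta-\nu)\log(1/\delta)\leq M\delta$ whenever $\delta>0$.
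\end{lemma}

\begin{proof}
An event of probability $p$ has entropy between $p\log(1/p)$ and $p\log(1/p)+p$. Using $\nu\log(\delta/\nu)\leq\delta-\nu$ and $\nu\leq2\delta$, we get
\[H(\chi_o)\leq\nu\log(1/\nu)+\nu+2r\nu\log2\leq\nu\log(1/\delta)+(1+4r)\delta.\]
Let $\kappa$ be the least positive probability of an edge symbol under $\mu$. Then $\PP(e_i\in S\mid x_{e_i})\leq\delta/\kappa$ almost surely, and so
\[\sum_{i=1}^rH(\chi_{e_i}\mid x_{e_i})\geq\delta\log(\kappa/\delta).\]
By Lemma \ref{L:entropy} we may take $M=1+4r+\log(1/\kappa)$.
\end{proof}

\subsection{The Main Result}

\begin{theorem}\label{T:general}
Let $\mu$ be a Markov measure on a tree shift $X$, let $\Omega$ be a Bernoulli shift, and let $Y$ be a branching tree shift. Let $\ell$ be given by Lemma \ref{L:pump} for $Y$. If $\phi\colon X\times\Omega\to Y$ is measurable and equivariant, then $\phi(x,\eta)_o$ is almost everywhere equal to a function of $x|_{B(o,\ell)}$.
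\end{theorem}

\begin{proof}
Let $z=(x,\eta)$ be a random point of $X\times\Omega$, with the coordinates of $\eta$ placed at the vertices, and let $y=\phi(z)$. The restrictions of $z$ to the two half-trees of an edge $e$ are independent given $x_e$.

\emph{Step 1: cutting and resampling.} Fix $L\geq4\ell+2$. Give the edges independent uniform labels, and call an edge a \emph{cut} if its label is the least among the edges within distance $L$ of it. Distinct cuts are at distance greater than $L$. The probability that a given edge is a cut is positive, and tends to $0$ as $L\to\infty$. The components of $T$ with the cuts deleted will be called \emph{clusters}.

For an oriented edge $e$, let $T_e$ be the half-tree into which it points. Using a further independent label attached to $e$, sample a configuration $\zeta_e$ on $T_e$ from the conditional law of $z|_{T_e}$ given $x_e$. This can be done equivariantly, since $\Gamma$ acts freely on oriented edges. For a cluster $C$, let $z^C$ agree with $z$ on $C$ and on the cuts adjacent to $C$, and with $\zeta_e$ on $T_e$ for each such cut $e$, oriented away from $C$. By the Markov property, conditionally on the set of cuts each $z^C$ has the same law as $z$. So $y^C=\phi(z^C)$ is almost surely a well defined point of $Y$. Set
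\[S=\bigcup_C\{\text{edges of }C\text{ which lie in }\Delta^\circ(y,y^C)\}.\]
We may bundle $\eta$ and all the auxiliary labels into a single family $\omega$ indexed by $\Gamma$. Thus Lemma \ref{L:sparse} applies to $S$, with $M$ independent of $L$.

We check that $\delta\to0$ as $L\to\infty$. Given $\varepsilon>0$, choose $n$ and a function of $z|_{B(o,n)}$ which equals $y_o$ with probability at least $1-\varepsilon$. If $C$ is the cluster of $o$, then
\[\nu\leq\PP(y_o\neq y^C_o)\leq2\varepsilon+\PP(B(o,n)\text{ contains a cut}).\]
Hence $\nu\to0$, and $\delta\leq r\nu$.

\emph{Step 2: $S$ is empty for large $L$.} Call a vertex a \emph{leaf} if it has degree one in $S$, and a \emph{fork} if it has degree at least three in $S$. Let $\lambda$ and $\beta$ be the probabilities that $o$ is a leaf and a fork, respectively. Then
\begin{equation}\label{E:euler}
2(\delta-\nu)=\EE\big[(\deg_S(o)-2)1_{\{\deg_S(o)\geq1\}}\big]\geq\beta-\lambda.
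\end{equation}

Let $e\in S$ lie in the cluster $C$. At most one cut is within distance $2\ell$ of $e$, so one of the two half-trees of $e$ contains no such cut. Follow a path with $2\ell$ edges in $\Delta^\circ(y,y^C)$ from the endpoint of $e$ into this half-tree. Every edge at an interior vertex of this path lies in $C$. Applying Lemma \ref{L:pump} (ii) to both halves of the path, we find two distinct forks in $C$ within distance $2\ell$ of $e$.

A vertex of a core has degree at least two in that core, so every leaf is an endpoint of a cut. The two endpoints of a cut lie in different clusters. Thus two leaves in the same cluster are at distance greater than $L\geq4\ell+2$. Let each leaf send unit mass to every fork of its cluster within distance $2\ell+1$. Each leaf sends at least $2$ and each fork receives at most $1$, so $2\lambda\leq\beta$.

Moreover, every endpoint of an edge of $S$ is within distance $2\ell+1$ of a fork. So $\nu\leq N\beta$, where $N$ is the number of vertices of $B(o,2\ell+1)$. Now (\ref{E:euler}) gives
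\[\delta-\nu\geq\frac\beta4\geq\frac{\delta}{4rN}.\]
If $0<\delta<1$, then Lemma \ref{L:sparse} implies $\log(1/\delta)\leq4rNM$. By Step 1 this is false for large $L$. We fix $L$ so large that $\delta=0$, so that $S$ is almost surely empty.

\emph{Step 3: locality.} Let $e$ be an edge leaving $B(o,\ell)$, oriented away from $o$. Consider the event that $e$ is a cut. It has positive probability and is independent of $z$. On this event the cluster $C$ of $o$ contains $B(o,\ell)$. If $y_o\neq y_o^C$, then by Lemma \ref{L:pump} (i) some edge of $B(o,\ell)$ lies in $\Delta^\circ(y,y^C)$, and hence in $S$. So $y_o=y_o^C$ almost surely on this event. But on this event $z^C$ is a function of the auxiliary labels and of the restriction of $z$ to the complement of $T_e$. Fixing the auxiliary labels by Fubini's theorem, we see that $y_o$ is almost surely a function of this restriction.

Consequently, resampling $z$ on $T_e$ given the rest does not change $y_o$. Do this successively for the finitely many edges leaving $B(o,\ell)$. The result is a copy of $z$ which is conditionally independent of $z$ given $z|_{B(o,\ell)}$, and has the same value of $y_o$. So $y_o$ is a function of $z|_{B(o,\ell)}$.

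Finally, resample a single coordinate $\eta_v$. By what we have just shown, $y$ changes in only finitely many cells. As $Y$ is branching, it does not change at all. Doing this for each $v\in B(o,\ell)$ shows that $y_o$ is a function of $x|_{B(o,\ell)}$.
\end{proof}

For the converse direction of Theorem \ref{T:main} (iii), we recover Haar measure from the topological dynamics.

\begin{lemma}\label{L:haar}
A topological conjugacy between branching algebraic tree shifts preserves Haar measure.
\end{lemma}

\begin{proof}
Let $X$ be such a shift. For a half-tree $Q$, let $N_Q$ be the group of points which vanish at all but finitely many cells of $Q$. For an edge $e$ with half-trees $Q,Q'$, put $P_e=N_Q+N_{Q'}$. By splicing, $P_e$ contains $\{x:x_e=0\}$, so it is open.

We claim that $\bigcap_eP_e=0$. Let $t$ lie in the intersection. For each edge $e$ leaving $B(o,\ell)$, oriented outward, there is a point $t^e$ which agrees with $t$ at all but finitely many cells of $T_e$, and vanishes at all but finitely many other cells. Then $t-\sum_et^e$ is finitely supported, so it is zero. The core of $\Delta(t^e,0)$ lies in $T_e$, so $t^e_o=0$ by Lemma \ref{L:pump} (i). Thus $t_o=0$. The same holds at every vertex, which proves the claim. By compactness, the cosets of the groups $P_E=\bigcap_{e\in E}P_e$, with $E$ finite, form a base for the topology.

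Local rules preserve the relation of agreeing at all but finitely many cells of $Q$. So a conjugacy maps the cosets of $N_Q$ bijectively onto the corresponding cosets in the target. The same follows for $P_e$ and for $P_E$. In particular $P_E$ has the same index on both sides, and its cosets have the same measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\Gamma$ be as in the theorem, and let $\Lambda$ be a free subgroup of finite index. Identify $K^\Gamma$ with $(K^{\Lambda\backslash\Gamma})^\Lambda$ using a transversal. Then $X$ and $Y$ are algebraic shifts of finite type over $\Lambda$, branching is preserved, and $\Omega$ is a Bernoulli shift over $\Lambda$. Recode $X,Y$ as tree shifts and apply Theorem \ref{T:general}. We find that $\phi$ is given almost everywhere by one of finitely many local rules applied to $x$. Since $m_X$ has full support, this rule maps all of $X$ into $Y$ and is $\Gamma$-equivariant everywhere. This proves (i) and (ii).

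For (iii), apply (i) to a measure conjugacy and to its inverse. The two continuous maps obtained are inverse to each other almost everywhere, hence everywhere. The converse is Lemma \ref{L:haar}.
\end{proof}

\section{Applications of the Results}

\subsection{The Branching Quotient of an Algebraic Action}

\begin{proposition}\label{P:quotient}
Every algebraic tree shift $X$ has an algebraic quotient $\pi_X\colon X\to X^\sharp$ which is a branching tree shift, such that every continuous equivariant map from $X$ to a branching tree shift factors through $\pi_X$.
\end{proposition}

\begin{proof}
Call $t\in X$ \emph{finitely ended} if its support lies within bounded distance of a finite union of rays. Such points form an invariant subgroup. Let $N_c\leq K_c$ be the group of their values at the cell $c$, and let $N=\{x\in X:x_c\in N_c\text{ for all }c\}$. The maps $N_v\to N_e$ are onto.

The finitely ended points are dense in $N$. Indeed, given a point of $N$ and a ball, we may splice in a finitely ended point across each edge leaving the ball. Also $X/N$ is the tree shift with groups $K_c/N_c$. To lift a point of the latter, work outward from $o$, and use an element of $N_v$ to make the lift at each new vertex $v$ agree with the lift at the preceding edge.

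Let $\phi$ be a continuous equivariant map to a branching tree shift, and let $t$ be finitely ended. Then $\Delta(\phi(x),\phi(x+t))$ lies within bounded distance of finitely many rays, so it is empty by Lemma \ref{L:pump}. By density, $\phi$ factors through $X/N$.

A point with thin support is finitely ended. So if $X$ is not branching, then $|K_o/N_o|<|K_o|$. Repeating the construction finitely many times, we reach a branching quotient with the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:quotient}]
The first assertion is Proposition \ref{P:quotient}. Let $\phi\colon X\times\Omega\to Y\times\Omega'$ be a measure conjugacy, and compose it with the projection to $Y^\sharp$. By Theorem \ref{T:main} and Proposition \ref{P:quotient}, the composite is almost everywhere $(x,\eta)\mapsto\phi^\sharp(\pi_X(x))$ for a continuous equivariant map $\phi^\sharp\colon X^\sharp\to Y^\sharp$. The same applies to $\phi^{-1}$. The maps $\phi^\sharp$ and $(\phi^{-1})^\sharp$ are inverse to each other almost everywhere, hence everywhere.
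\end{proof}

\subsection{Affine Rigidity of Parity-Check Shifts}\label{S:parity}

Let $\mathcal T$ be a locally finite tree with all degrees at least three. Call the two classes of its bipartition \emph{sites} and \emph{checks}, and let $J$ be the set of sites. Suppose a virtually free group $\Gamma$ acts properly and cocompactly on $\mathcal T$, preserves the bipartition, and acts freely on $J$. For a compact metrizable abelian group $V$ on which $\Gamma$ acts by automorphisms, set
\[Z_V=\Big\{x\in V^J:\sum_{i\sim c}x(i)=0\text{ for every check }c\Big\},\qquad(gx)(i)=g\cdot x(g^{-1}i).\]
If $V$ is finite, this is an algebraic shift of finite type in the coordinates $g^{-1}\cdot x(gi)$, where $i$ runs over orbit representatives. For a check $c$ adjacent to a site $i$, let $J(i,c)$ consist of $i$ and all sites reached from $i$ through $c$.

Working outward, any values with sum zero at the sites of one check extend to a point of $Z_V$. Two points with the same value at $i$ can be spliced along the sets $J(i,c)$. So under Haar measure the restrictions of $x$ to these sets are independent given $x(i)$. Since a check has at least three sites, the values at any two of them are independent. It follows that the restrictions of $x$ to two subtrees separated by a check are independent. Hence the action on $Z_V$ is mixing.

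\begin{proposition}\label{P:affine}
Let $V,W$ be finite $\ZZ(\Gamma)$-modules. Then $Z_W$ is branching, and every measurable equivariant map $\phi\colon Z_V\to Z_W$ is almost everywhere of the form $x\mapsto\theta\circ x+w$, with $\theta\in\Hom_{\ZZ(\Gamma)}(V,W)$ and $w$ a fixed point.
\end{proposition}

\begin{proof}
If $t\in Z_W$ and $t(i)\neq0$, then each check at $i$ has another site where $t$ is nonzero. Iterating, the support of $t$ meets each $J(i,c)$ in a set of exponential growth. A thin set is finite or lies within bounded distance of a line, so $Z_W$ is branching. By Theorem \ref{T:main} we may assume that $\phi$ is continuous.

If $x,x'$ agree on $J(i,c)$, then $\phi(x)-\phi(x')$ vanishes at all but finitely many sites of $J(i,c)$, and so it vanishes at $i$. If we only know that $x(i)=x'(i)$, then splicing gives a point which agrees with $x$ on $J(i,c)$ and with $x'$ on $J(i,c')$ for another check $c'$ at $i$. Hence $\phi(x)(i)=\phi_i(x(i))$ for some maps $\phi_i\colon V\to W$.

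Subtracting the fixed point $w=\phi(0)$, we may assume that $\phi_i(0)=0$ for all $i$. Let $i,j,k$ be distinct sites of a check. Put $u,u',-u-u'$ at these sites and $0$ at its other sites. Then
\[\phi_i(u)+\phi_j(u')+\phi_k(-u-u')=0\qquad\text{for all }u,u'\in V.\]
Setting one variable equal to zero gives $\phi_i(u)=-\phi_k(-u)=\phi_j(u)$, and then the equation says that $\phi_i$ is additive. Since $\mathcal T$ is connected, all the $\phi_i$ equal a single homomorphism $\theta$. Equivariance of $\phi$ says that $\theta$ is a module map.
\end{proof}

For $k>d\geq3$, Austin-Bowen-Shriver take $\Gamma$ to be the free product of $d$ cyclic groups of order $k$. Their shift consists of the $x\in(\ZZ/2\ZZ)^\Gamma$ which sum to zero on every left coset of every free factor. They prove that along some sofic approximation it has completely positive entropy, with entropy $(1-d/k)\log2$ \cite[Theorem A]{ABS}.

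\begin{cor}\label{C:ABS}
The group of measure-preserving automorphisms commuting with the Austin-Bowen-Shriver action is trivial if $k$ is odd, and has order two if $k$ is even.
\end{cor}

\begin{proof}
The action is $Z_{\ZZ/2\ZZ}$, with the elements of $\Gamma$ as sites and the cosets as checks. By Proposition \ref{P:affine}, an automorphism is a translation by a constant configuration. The constant $1$ satisfies the checks exactly when $k$ is even.
\end{proof}

\subsection{Completely Positive Entropy}

We now prove Theorem \ref{T:cpe}. The entropy statement is the analogue for our family of \cite[Theorem A]{ABS}. Let $\Gamma=\FF_r$ with $r\geq4$, and split the free generators into two sets $E_1,E_2$ of size at least two. The sites are $\Gamma\times\{1,2\}$ and the checks are the elements of $\Gamma$. For $j=1,2$, join the check $g$ to $(g,j)$, and to $(gs,j)$ for each $s\in E_j$. Contracting the edges from $g$ to $(g,1)$ and $(g,2)$ gives the Cayley tree, so this graph is a tree. A site of type $j$ has degree $d_j=|E_j|+1\geq3$, and a check has degree $k=d_1+d_2$. This defines $Z_V$.

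Let $\alpha$ be the generating observable which records the values at the sites of the check $o$. For an invariant measure $\mu$ on $Z_V$, put $F(\mu)=H(\alpha)-\sum_iI(\alpha;s_i\alpha)$, and let $f(\mu)$ be the $f$-invariant. We use two theorems of Bowen.

(a): We have $f(\mu)\leq F(\mu)$, with equality if and only if the process generated by $\alpha$ is a Markov chain \cite{BM}. Such a chain is determined by the laws of the pairs $(\alpha,s_i\alpha)$.

(b): Let $\sigma$ be uniform in $\Hom(\Gamma,S_n)$, and let $N(\sigma,\mathcal O)$ be the number of labelings of $\{1,\dots,n\}$ by values of $\alpha$ whose empirical measure lies in $\mathcal O$. Then
\[f(\mu)=\inf_{\mathcal O}\limsup_{n\to\infty}\frac1n\log\EE N(\sigma,\mathcal O),\]
where $\mathcal O$ runs over weak$^*$ neighborhoods of the law of this process \cite{Br}.

\begin{lemma}\label{L:max}
For every invariant measure $\mu$ on $Z_V$ we have $f(\mu)\leq\log|V|$, with equality exactly when $\mu$ is Haar measure.
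\end{lemma}

\begin{proof}
Let $H_j$ be the entropy of the value at a site of type $j$. Any $k-1$ values at a check determine $\alpha$, so $H(\alpha)\leq\frac{k-1}k(d_1H_1+d_2H_2)$. For $s\in E_j$ the checks $o$ and $s$ share a site of type $j$. So $I(\alpha;s\alpha)\geq H_j$, with equality exactly when $\alpha$ and $s\alpha$ are independent given the value at that site. Therefore
\[F(\mu)\leq\sum_{j=1,2}\Big(\frac{k-1}kd_j-(d_j-1)\Big)H_j=\frac{d_2H_1+d_1H_2}k\leq\log|V|.\]
Equality holds if and only if $\alpha$ is uniform and these conditional independences hold. This means that the pairs $(\alpha,s_i\alpha)$ have the same laws as under Haar measure. Haar measure is a Markov chain, so (a) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cpe}]
Part (ii) is Proposition \ref{P:affine}, and (iii) follows by applying (ii) to a conjugacy and its inverse. We have seen that the action is mixing. A nontrivial mixing action of a torsion-free group is essentially free. It remains to treat entropy.

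Write $h=\log|V|$ and $m=m_{Z_V}$. For $\sigma\in\Hom(\Gamma,S_n)$, let $Z_V(\sigma)$ be the group of equivariant maps $\psi\colon\{1,\dots,n\}\to Z_V$. Such a map is given by $2n$ elements of $V$ subject to $n$ linear equations with values in $V$. So
\begin{equation}\label{E:count}
|Z_V(\sigma)|\geq e^{hn}.
\end{equation}
The image $\mu_\psi$ of the uniform measure under $\psi$ is invariant, and $\psi$ is determined by $\alpha\circ\psi$.

Choose $\sigma_n$ uniformly and independently for each $n$. Let $\mathcal K$ be a closed set of invariant measures on $Z_V$ which does not contain $m$. By Lemma \ref{L:max} and (b), we can cover $\mathcal K$ by finitely many open sets $\mathcal O$ for which $\EE N(\sigma_n,\mathcal O)$ has exponential growth rate less than $h$. By Markov's inequality and the Borel-Cantelli lemma, there is $c>0$ such that almost surely
\begin{equation}\label{E:bad}
|\{\psi\in Z_V(\sigma_n):\mu_\psi\in\mathcal K\}|\leq e^{(h-c)n}\quad\text{for all large }n.
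\end{equation}
There are countably many $V$, and $m$ has a countable neighborhood base. So almost surely this holds for all $V$ and $\mathcal K$ at once, with $c$ depending on both. Along a sufficiently sparse fixed subsequence, $\Sigma=(\sigma_n)$ is almost surely a sofic approximation. The same use of (b) shows that almost surely the entropy of each $Z_V$ along $\Sigma$ is at most $\log|V|$. Fix $\Sigma$ with all these properties.

By (\ref{E:count}) and (\ref{E:bad}), for every neighborhood $\mathcal O$ of $m$ and all large $n$, at least $e^{hn}/2$ maps $\psi$ have $\mu_\psi\in\mathcal O$. So the entropy of $Z_V$ is $h$.

Now fix a nontrivial factor, and a two-valued observable $\beta$ of that factor which is not almost surely constant. Choose $\varepsilon>0$ so that $\beta(x)\neq\beta(x')$ with $m\otimes m$-probability greater than $7\varepsilon$. Choose a continuous observable $b_0$ with $m(b_0\neq\beta)<\varepsilon$. Let $\mathcal K$ be the set of invariant measures on $Z_V\times Z_V=Z_{V\oplus V}$ which give the set $\{b_0(x)\neq b_0(x')\}$ mass at most $4\varepsilon$. It is closed and does not contain $m\otimes m$. Let $c>0$ be given by (\ref{E:bad}) for $V\oplus V$ and $\mathcal K$.

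We use Kerr's definition of sofic entropy by finite partitions \cite{Ke}. Let $\beta'$ be any finite observable of the factor with $\beta=\pi\circ\beta'$ for some map $\pi$, and fix a finite window in $\Gamma$ and a tolerance. It is enough to show that the corresponding microstates for $\beta'$ have at least $e^{cn}/4$ distinct images under $\pi$ for all large $n$.

Choose a continuous observable $b$ sufficiently close to $\beta'$ in measure. There is then a neighborhood $\mathcal O$ of $m$ such that, whenever $\mu_\psi\in\mathcal O$, the labeling $b\circ\psi$ is a microstate for $\beta'$ and $\pi\circ b\circ\psi$ differs from $b_0\circ\psi$ in at most $2\varepsilon n$ places. If two such maps $\psi,\psi'$ satisfy $\pi\circ b\circ\psi=\pi\circ b\circ\psi'$, then $\mu_{(\psi,\psi')}\in\mathcal K$. There are at most $e^{(2h-c)n}$ such pairs. By the Cauchy-Schwarz inequality, the number of distinct labelings $\pi\circ b\circ\psi$ is at least
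\[\frac{(e^{hn}/2)^2}{e^{(2h-c)n}}=\frac{e^{cn}}4.\]
As $c$ does not depend on $\beta'$, the window or the tolerance, the factor has entropy at least $c$.
\end{proof}

\subsection{Larger Acting Groups}

Every torsion-free acylindrically hyperbolic group contains a malnormal copy of $\FF_4$, since it contains a hyperbolically embedded one \cite{DGO}. So the following applies to all countable such groups, including $\FF_2$ and the closed hyperbolic surface groups.

\begin{cor}\label{C:coind}
Let $\Gamma=\FF_4$ be malnormal in a countable group $G$, and let $\widetilde Z_V$ be the algebraic $G$-action coinduced from the action $Z_V$ of Theorem \ref{T:cpe}. Every measurable $G$-equivariant map $\widetilde Z_V\to\widetilde Z_W$ is almost everywhere affine, and these actions are measure conjugate if and only if $V\cong W$. If $G$ is sofic, then $\widetilde Z_V$ has topological entropy at least $\log|V|$ for every sofic approximation.
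\end{cor}

\begin{proof}
By definition $\widetilde Z_V$ consists of the maps $\xi\colon G\to Z_V$ with $\xi(g\gamma)=\gamma^{-1}\xi(g)$ for $\gamma\in\Gamma$. By malnormality, $\Gamma$ acts freely on the cosets in $G/\Gamma$ other than $\Gamma$. So as a $\Gamma$-action, $\widetilde Z_V$ is the product of the coordinate $\xi(1)\in Z_V$ with a Bernoulli shift. If $\phi$ is equivariant, then Theorem \ref{T:main} (ii) and Proposition \ref{P:affine} give $\phi(\xi)(1)=\theta\circ\xi(1)+w$. Hence $\phi(\xi)(g)=\theta\circ\xi(g)+w$ for all $g\in G$, and the first two assertions follow.

Hayes shows that the topological entropy of a coinduced action equals that of the original action with respect to the restricted approximation \cite[Section 6.3]{Ha}. A sofic approximation of a free group may be taken to consist of homomorphisms, so (\ref{E:count}) gives the last assertion.
\end{proof}

\subsection{Actions on Connected Groups}

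Lemma \ref{L:sparse} uses finiteness of the alphabet. When every site lies in many checks, a spectral estimate can take its place.

\begin{proof}[Proof of Theorem \ref{T:connected}]
The action is a parity-check shift whose sites are the elements of $\Gamma$ and whose checks are the cosets $g\ip{s_j}$. In particular it is mixing. We measure distance in the word metric of the generators $s_j^{\pm1}$, and write $o$ for the identity. First let $W=\TT$. Let $\phi\colon Z_V\to Z_\TT$ be measurable and equivariant, let $x$ be Haar distributed, and put $y=\phi(x)$.

We repeat Step 1 of Theorem \ref{T:general}, now cutting at sites. Using independent labels, choose a set of cut sites at mutual distance greater than $L$, with density $\varepsilon>0$ tending to $0$ as $L\to\infty$. A cluster is a maximal set of checks connected through uncut sites. For a cluster $C$, form $x^C$ by keeping $x$ on the sites of its checks and resampling $x$ beyond each of its cut sites $i$, conditionally on $x(i)$. We use one independent label for each incident pair of a site and a check. Let $y^C=\phi(x^C)$.

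If $i$ is an uncut site of $C$, let $u(i)\in[-\frac12,\frac12)$ represent $y(i)-y^C(i)$. Put $u(i)=0$ at cut sites. Let $S=\{i:|u(i)|\geq\frac14\}$, and set
\[q=\EE\,u(o)^2,\qquad p=\PP(o\in S)\leq16q.\]
As before, measurability of $\phi$ gives $q\to0$ as $L\to\infty$.

Let $A=\sum_j(s_j+s_j^{-1})$. The Schur test with weights $(2d-2)^{-|g|/2}$ shows that the norm of $A$ on $\ell^2(\Gamma)$ is at most $1+2\sqrt{2d-2}\leq\rho$, where $\rho=3\sqrt d$. By mixing, the nontrivial characters of $Z_V$ have finite stabilizers. So the representation of $\Gamma$ on mean zero functions of $x$ and the labels embeds in a multiple of the regular representation. On constants $A$ acts as $2d$. Writing $\tau_j=u(o)+u(s_j)+u(s_j^2)$, we obtain
\[\frac13\sum_j\EE\tau_j^2=dq+\ip{Au(o),u(o)}\geq(d-\rho)q,\qquad\sum_j\PP(o,s_j\in S)\leq\frac{\rho p}2+dp^2.\]
If the check $\ip{s_j}$ has a cut site, which has probability at most $3\varepsilon$, then $|\tau_j|\leq1$. Otherwise $\tau_j\in\{0,\pm1\}$, and $\tau_j\neq0$ forces two of its three sites to lie in $S$. Hence $\frac13\EE\tau_j^2\leq\PP(o,s_j\in S)+\varepsilon$. Combining these estimates,
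\[(d-9\rho-16dp)\,q\leq d\varepsilon.\]
Since $d\geq1000$ we have $9\rho<0.86d$. So $q\leq10\varepsilon$ for all large $L$.

Fix a check $c$ at $o$. On the event that $o$ is cut, let $C$ be the cluster of $c$, and let $t=y-y^C\in Z_\TT$. If $i,i',i''$ are the sites of a check, then $|t(i')|^2+|t(i'')|^2\geq\frac12|t(i)|^2$. By induction, the sum of $|t(i)|^2$ over the sites of $J(o,c)$ at distance $n\geq1$ from $o$ is at least $\frac12(\frac{d-1}2)^{n-1}|t(o)|^2$. If $2n\leq L$, these are uncut sites of $C$, and $o$ is the only cut site within distance $n$ of any of them. Mass transport gives
\[10\varepsilon\geq q\geq\frac\varepsilon2\Big(\frac{d-1}2\Big)^{n-1}\EE\big[\,|y(o)-y^C(o)|^2\bigm|o\text{ is cut}\,\big].\]
So the conditional expectation tends to $0$ as $L\to\infty$. When $o$ is cut, $y^C(o)$ is a function of the labels and of $x|_{J(o,c)}$. Fixing suitable labels, we see that $y(o)$ is a limit in probability of functions of $x|_{J(o,c)}$, and so it is such a function. This holds for two different checks $c$, and the two restrictions are independent given $x(o)$. Thus $y(g)=\phi_0(x(g))$ for a measurable map $\phi_0\colon V\to\TT$.

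Put $\Phi=\exp(2\pi i\phi_0)$. The check equation says that $\Phi(v)\Phi(v')=\overline{\Phi(-v-v')}$ for almost all $v,v'\in V$. Taking Fourier coefficients on $V\times V$ gives $\widehat\Phi(\chi)\widehat\Phi(\chi')=0$ for $\chi\neq\chi'$. So $\Phi$ is a constant multiple of a character, which proves the theorem for $W=\TT$.

For general $W$, embed $W$ as a closed subgroup of a countable power of $\TT$, and apply this to each coordinate. The resulting continuous affine map on $V$ takes values in $W$ almost everywhere, hence everywhere. The last assertion follows by applying the result to a conjugacy and its inverse.
\end{proof}

\section{Remaining Questions and Conjectures}\label{S:questions}

The main case we leave open is that of the principal actions whose entropy is computed in \cite{Ha}.

\begin{question}
Let $f=1+a+b\in\ZZ(\FF_2)$, where $a,b$ are free generators. Is every measure-preserving automorphism of $X_f$ which commutes with the action affine?
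\end{question}

Proposition \ref{P:affine} gives a positive answer for the same equation with values in any finite abelian group. The proof of Theorem \ref{T:connected} does not apply to $X_f$, because $f$ is not bounded below on $\ell^2(\FF_2)$.

\begin{question}
For which mixing branching algebraic shifts of finite type does topological conjugacy imply isomorphism of the dual modules?
\end{question}

Our arguments need a tree, but we expect that the phenomenon depends only on non-amenability.

\begin{conjecture}
Every countable non-amenable sofic group has an essentially free mixing algebraic action which has positive Haar entropy for some sofic approximation, and all of whose measurable equivariant self-maps are affine.
\end{conjecture}

\end{document}
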